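\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\PB}{\PP^1_{\mathrm{Berk}}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\hh}{\hat h}
\newcommand{\Kbar}{\overline K}
\newcommand{\bad}{\Omega_{\mathrm{bad}}}
\DeclareMathOperator{\Prep}{Prep}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{Common Preperiodic Points in Positive Characteristic}
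\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
DeMarco, Krieger and Ye conjectured that two complex rational maps of a given
degree have either the same preperiodic points, or only boundedly many in
common. We prove this statement over all fields of positive characteristic. The
bound depends on the degrees of the maps and not on the characteristic, and the
maps may be inseparable or wildly ramified.

We first attach a resolvent kernel to the canonical measure of a rational map on
the Berkovich line, and use it to determine the sign of the energy of a fibre.
We then pass from a sequence of counterexamples to a pair of maps $f,g$ over one
field with a product formula. There, an energy argument shows that infinitely
many components of the curves $f^k(x)=f^k(y)$ have finite orbit under $f$ and
$g$. These curves survive specialization, and they generate infinitely many
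common preperiodic points.

Over the complex numbers the conjecture was proved this year by Ji and Yap and
by DeMarco and Mavraki, following work of Gong and Yap on polynomials. Those
proofs use a rigidity theorem for canonical measures in residue characteristic
zero. Such rigidity fails in characteristic $p$, and our argument does not use
it.
\end{abstract}

\maketitle
\tableofcontents

\section{The uniform bound.}

Let $f$ and $g$ be rational maps of degrees $d,e\ge2$ over an algebraically
closed field, and let $\Prep(f)$ and $\Prep(g)$ be their sets of preperiodic
points. In this section we state our results about $\Prep(f)\cap\Prep(g)$ and
compare them with what is known in characteristic $0$. The qualitative
statement, which we will use several times, is the following.

\begin{theorem}\label{ThmBD}
{\rm (Baker--DeMarco \cite{BD}; Carney \cite{Ca} for arbitrary fields)}
If $\Prep(f)\cap\Prep(g)$ is infinite, then $\Prep(f)=\Prep(g)$.
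\end{theorem}

DeMarco, Krieger and Ye (\cite{DKY2}, Conjecture 1.4) conjectured that over
$\CC$ a finite intersection has size bounded in terms of the degree. They proved
this for quadratic polynomials and for the Legendre family of Latt\`es maps
(\cite{DKY1}, \cite{DKY2}). Further cases are due to Poineau \cite{Po},
Mavraki--Schmidt \cite{MS}, DeMarco--Mavraki \cite{DM1} and Gong--Yap \cite{GY}.
The conjecture over $\CC$ was then settled by Ji--Yap \cite{JY} and
DeMarco--Mavraki \cite{DM2}. Our main result treats the remaining
characteristics.

\begin{theorem}\label{ThmMain}
For all $d,e\ge2$ there is a constant $B=B(d,e)$ with the following property. If
$f$ and $g$ are rational maps of degrees $d$ and $e$ over an algebraically
closed field of any positive characteristic, then
\[
\Prep(f)=\Prep(g)\qquad\text{or}\qquad \#\big(\Prep(f)\cap\Prep(g)\big)\le B .
\]
\end{theorem}

For example, two Drinfeld $\FF_q[T]$-modules of bounded rank over the same field
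have either the same torsion points or boundedly many in common. Our proof does
not give an explicit value of $B$.

We will prove a stronger statement about points of small height. Let $K$ be an
infinite, finitely generated field of characteristic $p$. Choose a normal
projective model of $K$ and an ample class on it. The prime divisors, weighted
by their degrees, give a product formula on $K$, and hence a height $h$ on each
$\PP^n(\Kbar)$. It vanishes exactly on $\PP^n(\overline\FF_p)$. Write $h(f)$ for
the height of the coefficient vector of $f$, and $\hh_f$ for the canonical
height.

\begin{theorem}\label{ThmSmall}
There are constants $\varepsilon>0$ and $B$, depending only on $d$ and $e$, with
the following property. Let $K$ be as above, and let $f,g\in\Kbar(z)$ have
degrees $d,e$. Suppose that $0,1,\infty$ are preperiodic for both maps, and that
$\Prep(f)\ne\Prep(g)$. Then at most $B$ points $x\in\PP^1(\Kbar)$ satisfy
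\[
\hh_f(x)+\hh_g(x)\ \le\ \varepsilon\,\big(h(f)+h(g)\big).
\]
\end{theorem}

Theorem \ref{ThmMain} follows from this. If there are three common preperiodic
points, move them to $0,1,\infty$, and let $K$ be the field generated by the
coefficients. If $K$ is finite, then both sets of preperiodic points equal
$\PP^1(\overline\FF_p)$. Otherwise Theorem \ref{ThmSmall} applies.

The proofs in \cite{JY} and \cite{DM2} use two facts about characteristic $0$.
One is the theorem of Ji and Yap that maps with the same nonarchimedean
canonical measure and positive Lyapunov exponent are dynamically related. The
other is McMullen's rigidity theorem, which supplies places where the exponent
is positive. The first two examples below show that neither step carries over.
The third shows that Theorem \ref{ThmSmall} needs a hypothesis on common
preperiodic points.

\begin{example}
Let $r(z)$ be a polynomial over $\FF_p[[t]]$ of degree less than $p$. Then the
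canonical measure of $(z^p-z)/t+r(z)$ is Haar measure on $\FF_p[[t]]$, whatever
$r$ is. A $p$-adic version appears in \cite{GY}.
\end{example}

\begin{example}
For odd $p$, the polynomial $z^{p^2}+tz^p+z^2$ over $\FF_p(t)$ is not
isotrivial. Its critical points $0$ and $\infty$ are fixed, and its Lyapunov
exponent is $0$ at every place.
\end{example}

\begin{example}
Put $f(z)=z^p+tz$ and $g(z)=f(z-c)+c$, where $\hh_f(c)$ is positive and as small
as we please. The only common preperiodic point is $\infty$. However, every
other point $x\in\Prep(f)$ has $\hh_g(x)=\hh_f(c)$.
\end{example}

\section{Potential theory on the Berkovich line.}

Let $\CC_v$ be a complete, algebraically closed field with a nontrivial
nonarchimedean absolute value and a countable dense subfield. Its characteristic
is arbitrary. In this section we collect the facts we need about $\PB$ over
$\CC_v$, which is a compact metrizable space. Unless another source is given,
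they can be found in (\cite{BR3}, Chapters 8--10).

\subsection{The Green's function.}

Let $f\in\CC_v(z)$ have degree $d\ge2$. Let $\mu$ be its canonical measure, $J$
the support of $\mu$, and $m_f(x)$ the multiplicity of $f$ at $x\in\PB$. Choose
a homogeneous lift $\tilde f$, let $\|\tilde f\|$ be the largest absolute value
of its coefficients, and put
\[
\rho(f)=2d\log\|\tilde f\|-\log|\Res(\tilde f)|\ \ge\ 0,\qquad
H(X)=\lim_{n\to\infty}d^{-n}\log\|\tilde f^n(X)\| .
\]
For type I points $x,y$ with lifts $X,Y\in\CC_v^2$, the Green's function of
$\mu$ is
\begin{equation}\label{Green}
G(x,y)=-\log|X\wedge Y|+H(X)+H(Y)-\frac{\log|\Res(\tilde f)|}{d(d-1)} .
\end{equation}
It extends to $\PB\times\PB$ as $-\log\|x,y\|+c(x)+c(y)$, where $\|x,y\|$ is the
spherical Hsia kernel and $c$ is continuous with $|c|\le\rho(f)$. Thus $G$ is
symmetric and lower semicontinuous, and $G\ge-2\rho(f)$. It is continuous off
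the diagonal and in each variable separately, and it is infinite only at pairs
$(x,x)$ with $x$ of type I. For each $y$, the function $G_y=G(\cdot,y)$
satisfies
\[
\Delta G_y=\delta_y-\mu,\qquad \int G_y\,d\mu=0 ,
\]
so $G$ is determined by $\mu$. If $w$ is any rational map of degree $n$ with
$w^*\mu=n\mu$, then
\begin{equation}\label{Inv}
G(w(x),y)=\sum_{w(y')=y}m_w(y')\,G(x,y') ,
\end{equation}
because both sides have the same Laplacian in $x$ and mean $0$. We will also use
the following facts.

\smallskip
(P1) The iterated preimages of a point not of type I equidistribute to $\mu$.
The set $J$ is totally invariant.

(P2) Either $\mu$ has no atoms, or $f$ is conjugate to a map with $\rho=0$. In
the second case $\mu=\delta_\zeta$ for a type II point $\zeta$, and
$G(x,y)\ge0$ is the length of $[\zeta,x]\cap[\zeta,y]$. The point $\zeta$ is the
Gauss point if and only if $\rho(f)=0$.

(P3) There are $C,\alpha>0$ such that $\mu\{y:\|x,y\|<r\}\le Cr^\alpha$ for all
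$x$ and $r$ (Favre--Rivera-Letelier \cite{FRL}, \S3).

(P4) The map $f$ has a repelling fixed point. This is either a type I fixed
point with multiplier of absolute value $>1$, or a type II fixed point with
multiplicity $\ge2$ (Rivera-Letelier \cite{RL}; for general $\CC_v$ see
\cite{BR3}, Chapter 10, or \cite{Be}, Chapter 12).

\subsection{Energy.}

For positive measures $\sigma,\sigma'$ write
$G(\sigma,\sigma')=\iint G\,d\sigma\,d\sigma'$. We identify effective divisors
with sums of Dirac masses. The next result is due to Baker and Rumely
(\cite{RB}, \S7; \cite{BR3}, Chapter 8).

\begin{theorem}\label{ThmEMP} {\rm (Energy Minimization Principle)}
Every probability measure $\sigma$ on $\PB$ has $G(\sigma,\sigma)\ge0$, with
equality only for $\sigma=\mu$.
\end{theorem}

We will apply it through the following two lemmas. They are the usual steps in
the energy proof of equidistribution, as in \cite{BR1}.

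\begin{lemma}\label{LemEnergy}
Let $\sigma_1,\sigma_2,\ldots$ be probability measures on $\PB$, and put
\[
E_r=\frac1{r(r-1)}\sum_{\substack{n,m\le r\\ n\ne m}}G(\sigma_n,\sigma_m).
\]
Then $\liminf E_r\ge0$. If $E_r\to0$ along a sequence of values of $r$, then
$\frac1r\sum_{n\le r}\sigma_n\to\mu$ weakly along that sequence.
\end{lemma}

\begin{proof}
Suppose $\frac1r\sum_{n\le r}\sigma_n\to\sigma$ along a subsequence. The average
of the measures $\sigma_n\times\sigma_m$ with $n\ne m$ then tends to
$\sigma\times\sigma$. Since $G$ is lower semicontinuous,
$\liminf E_r\ge G(\sigma,\sigma)$ along that subsequence. Both assertions follow
from Theorem \ref{ThmEMP} and weak compactness.
\end{proof}

\begin{lemma}\label{LemL1}
Let $\varphi_r$ be measurable functions on a measure space, bounded below by one
integrable function. If $\liminf\varphi_r\ge0$ pointwise and
$\limsup\int\varphi_r\le0$, then $\int|\varphi_r|\to0$. In particular, each
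subsequence has a further subsequence which tends to $0$ almost everywhere.
\end{lemma}

\begin{proof}
By dominated convergence, the integrals of the negative parts tend to $0$. Hence
so do the integrals of the positive parts.
\end{proof}

\section{The resolvent kernel.}

In this section we assume that $\mu$ has no atoms, and we construct the kernel
$R_\lambda(x,y)$ which inverts the operator
$\varphi\mapsto\Delta\varphi+\lambda\varphi\mu$. It depends only on $\mu$, and
every map which preserves $\mu$ acts on it by rescaling $\lambda$. This will let
us compare two such maps without knowing of any relation between them. For the
spectral theory of Green's operators on metrized graphs, see \cite{BR2}. For
Laplacians on a complex Julia set which rescale under the dynamics, see
\cite{RT}.

\subsection{Definition of the kernel.}

Write $\langle\ ,\ \rangle$ for the inner product on $L^2(\mu)$. By (P3), the
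functions $G_x$ have exponentially small tails, uniformly in $x$. If $x_n\to x$
then $G_{x_n}\to G_x$ pointwise, and therefore in $L^2(\mu)$. Thus
$x\mapsto G_x$ is a continuous map from $\PB$ to $L^2(\mu)$.

The formula $\cG\psi(x)=\langle\psi,G_x\rangle$ defines a bounded self-adjoint
operator on $L^2(\mu)$, with $\cG1=0$. It is positive semidefinite, as one sees
by applying Theorem \ref{ThmEMP} to $(1+t\psi)\mu$, where $\psi$ is bounded of
mean $0$ and $t$ is small.

\begin{definition}
For $\lambda>0$ and $x,y\in\PB$, put
\[
N_\lambda(x,y)=\lambda\big\langle(1+\lambda\cG)^{-1}G_x,\,G_y\big\rangle-\frac1\lambda,
\qquad R_\lambda(x,y)=G(x,y)-N_\lambda(x,y).
\]
\end{definition}

The kernel $N_\lambda$ is symmetric, finite and jointly continuous. Hence
$R_\lambda$ is symmetric, is continuous in each variable, and is infinite
exactly where $G$ is. We always interpret $R_\lambda-R_{\lambda'}$ as the
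continuous kernel $N_{\lambda'}-N_\lambda$. In $L^2(\mu)$ we have
$R_\lambda(x,\cdot)=(1+\lambda\cG)^{-1}G_x+1/\lambda$. It follows that
$\int R_\lambda(x,\cdot)\,d\mu=1/\lambda$ and
\begin{equation}\label{IntEq}
R_\lambda(x,y)=G(x,y)+\frac1\lambda-\lambda\big\langle R_\lambda(x,\cdot),G_y\big\rangle .
\end{equation}
Taking the Laplacian in $y$ gives
\begin{equation}\label{DiffEq}
\Delta R_\lambda(x,\cdot)+\lambda R_\lambda(x,\cdot)\,\mu=\delta_x .
\end{equation}

\begin{proposition}\label{PropScale} {\rm (Rescaling Formula)}
Let $w$ be a rational map of degree $n$ with $w^*\mu=n\mu$. Then
\[
R_\lambda(w(x),y)=\sum_{w(y')=y}m_w(y')\,R_{n\lambda}(x,y'),
\]
and the same formula holds with $N$ in place of $R$.
\end{proposition}

\begin{proof}
Put $T\psi=\psi\circ w$. The adjoint of $T$ on $L^2(\mu)$ is
$T^*\psi(y)=\frac1n\sum m_w(y')\psi(y')$. By (\ref{Inv}),
\[
TG_y=\sum m_w(y')G_{y'},\qquad G_{w(x)}=nT^*G_x .
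\]
The second identity gives $T\cG=n\cG T$, so
$(1+n\lambda\cG)^{-1}T=T(1+\lambda\cG)^{-1}$. Therefore
\begin{align*}
\sum m_w(y')N_{n\lambda}(x,y')
&=n\lambda\big\langle G_x,(1+n\lambda\cG)^{-1}TG_y\big\rangle-\frac1\lambda\\
&=\lambda\big\langle nT^*G_x,(1+\lambda\cG)^{-1}G_y\big\rangle-\frac1\lambda
\ =\ N_\lambda(w(x),y).
\end{align*}
Subtracting this from (\ref{Inv}) gives the formula for $R$.
\end{proof}

\subsection{Positivity and decay.}

\begin{lemma}\label{LemMax} {\rm (Maximum Principle)}
Let $U\subset\PB$ be open, and let $\lambda>0$. Let $\varphi$ be a linear
combination of a constant and of functions $R_{\lambda'}(x,\cdot)$, which is
continuous on $\overline U$ with values in $(-\infty,\infty]$. If
$\Delta\varphi+\lambda\varphi\mu\ge0$ on $U$ and $\varphi\ge0$ on $\partial U$,
then $\varphi\ge0$ on $U$.
\end{lemma}

\begin{proof}
Suppose the minimum of $\varphi$ on $\overline U$ is negative. Let $W$ be a
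component of $U\cap\{\varphi<0\}$ on which it is attained. On $W$ we have
$\Delta\varphi\ge0$, so $\varphi$ is superharmonic there. As it attains its
minimum, it is constant on $W$. But $\varphi\ge0$ on $\partial W$, so
$\partial W$ is empty and $W=\PB$. Then $\varphi$ is a negative constant,
contrary to $\Delta\varphi+\lambda\varphi\mu\ge0$.
\end{proof}

\begin{proposition}\label{PropRes} \ \

$A)$ $R_\lambda\ge0$, and $R_\lambda-R_{\lambda'}\ge0$ whenever
$\lambda\le\lambda'$.

$B)$ Suppose $\zeta$ is not of type {\rm I}. Then
$R_\lambda(\zeta,y)\le R_\lambda(\zeta,\zeta)$ for all $y$, and
$R_\lambda(\zeta,\zeta)\ge1/\lambda$. The function
\[
h^\zeta_\lambda(y)=R_\lambda(\zeta,y)/R_\lambda(\zeta,\zeta)
\]
is nonincreasing in $\lambda$.

$C)$ For $\mu$-almost every $y$, the following holds as $\lambda\to\infty$. For
every $x\ne y$ we have $R_\lambda(x,y)\to0$, and if $x$ is not of type {\rm I}
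then also $R_\lambda(x,y)/R_\lambda(x,x)\to0$.
\end{proposition}

\begin{proof}
(A) Apply Lemma \ref{LemMax} with $U=\PB$, first to $R_\lambda(x,\cdot)$ and
then to $\varphi=R_\lambda(x,\cdot)-R_{\lambda'}(x,\cdot)$. By (\ref{DiffEq}),
the latter satisfies
$\Delta\varphi+\lambda\varphi\mu=(\lambda'-\lambda)R_{\lambda'}(x,\cdot)\mu\ge0$.

(B) Take $U=\PB\backslash\{\zeta\}$. The function
$\varphi=R_\lambda(\zeta,\zeta)-R_\lambda(\zeta,\cdot)$ vanishes at $\zeta$, and
$\Delta\varphi+\lambda\varphi\mu=\lambda R_\lambda(\zeta,\zeta)\mu\ge0$ on $U$.
Hence $\varphi\ge0$. Integrating against $\mu$ gives
$R_\lambda(\zeta,\zeta)\ge1/\lambda$. If $\lambda\le\lambda'$, then
$\varphi=h^\zeta_\lambda-h^\zeta_{\lambda'}$ vanishes at $\zeta$, and
$\Delta\varphi+\lambda\varphi\mu=(\lambda'-\lambda)h^\zeta_{\lambda'}\mu\ge0$ on
$U$. Again $\varphi\ge0$.

(C) Fix a type II point $\zeta$, and let $h$ be the decreasing limit of the
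$h^\zeta_\lambda$. We claim that $h=0$ almost everywhere. Suppose that
$\gamma=\int h\,d\mu>0$. Since
$\int h^\zeta_\lambda\,d\mu=1/(\lambda R_\lambda(\zeta,\zeta))$, we have
$\lambda R_\lambda(\zeta,\zeta)\to1/\gamma$, and so $R_\lambda(\zeta,\cdot)\to0$
uniformly. In the limit, (\ref{IntEq}) becomes
$G(\zeta,y)=\gamma^{-1}\langle h,G_y\rangle$. Taking Laplacians gives
$\delta_\zeta=\gamma^{-1}h\mu$, which is impossible because $\mu$ has no atoms.

There are only countably many type II points. Hence for almost every $y$ we have
$h^\zeta_\lambda(y)\to0$ for all such $\zeta$. Given $x\ne y$, choose $\zeta$
strictly between $x$ and $y$, and let $U$ be the component of
$\PB\backslash\{\zeta\}$ containing $y$. Lemma \ref{LemMax}, applied on $U$ to
$R_\lambda(x,\zeta)h^\zeta_\lambda-R_\lambda(x,\cdot)$, gives
\[
R_\lambda(x,y)\le R_\lambda(x,\zeta)\,h^\zeta_\lambda(y).
\]
Here $R_\lambda(x,\zeta)\le R_1(x,\zeta)<\infty$ for $\lambda\ge1$. If $x$ is
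not of type I, then also $R_\lambda(x,\zeta)\le R_\lambda(x,x)$. Both assertions
follow.
\end{proof}

\section{The energy of a fibre.}

In this section we prove the local inequality on which the global argument
depends. We continue to assume that $\mu$ has no atoms.

Let $q$ be the inseparable degree of $f$, so that $f(z)=s(z)^q$ with $s$
separable. Then $m_f\ge q$ everywhere.

\begin{definition}
The map $f$ is {\it split} if $m_f(\xi)=q$ for $\mu$-almost every $\xi$.
\end{definition}

Since $f^*\mu=d\mu$, images and preimages of null sets under $f$ are null. So if
$f$ is split, almost every fibre consists of $d/q$ distinct points of $\PB$,
each with multiplicity $q$. Write $\sum_{\xi'}$ for the sum over the points
$\xi'\ne\xi$ with $f(\xi')=f(\xi)$, and put
\[
S(\xi)=\sum_{\xi'}G(\xi,\xi').
\]

\begin{proposition}\label{PropLocal}
Suppose that $f$ is split and that $S$ is $\mu$-integrable. Let $g$ be a map of
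degree $e\ge2$ with the same canonical measure as $f$. Suppose that for all but
finitely many $x\in\Prep(f)$, the sequence $g^n(x)$ accumulates at every point
of $J$. Then
\[
\int S\,d\mu<0 .
\]
\end{proposition}

\begin{proof}
We distinguish three cases.

\medskip
\noindent I. {\it The map $f$ is inseparable.}

Put $u(\xi)=G(\xi,\xi)$. This function is lower semicontinuous, and it is
positive by Theorem \ref{ThmEMP}. Since $m_f\ge2$ everywhere, (\ref{Inv}) gives
$u(f(\xi))\ge2u(\xi)-2d\rho(f)$. For large $L$, the closed set $\{u\le L\}$ is
therefore nonempty and backward invariant. It contains no type I points, so it
contains $J$ by (P1). Hence $\tau=\int u\,d\mu$ is finite and positive. As $f$
is split, $u\circ f=q(u+S)$ almost everywhere. Integrating gives
$\int S\,d\mu=\tau/q-\tau<0$.

\medskip
For the rest of the proof $q=1$. Put
\[
A_\lambda=R_\lambda-R_{d\lambda}=N_{d\lambda}-N_\lambda .
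\]
This kernel is continuous and nonnegative, and it satisfies the Rescaling
Formula for both $f$ and $g$. By (P4), one of the next two cases occurs.

\medskip
\noindent II. {\it There is a repelling fixed point $x_0$ of type {\rm I}.}

Let $\beta$ be its multiplier. Take $w=f$ and $y=x_0$ in (\ref{Inv}), and let
$x\to x_0$ through type I points. We find that
$\sum m_f(x')G(x_0,x')=-\log|\beta|$, where $x'$ runs over the preimages of
$x_0$ other than $x_0$. Since $N_{d\lambda}\le G$, the Rescaling Formula gives
\[
A_\lambda(x_0,x_0)=-\sum m_f(x')N_{d\lambda}(x_0,x')\ \ge\ \log|\beta|\ >\ 0
\]
for every $\lambda$.

The backward orbit of $x_0$ is infinite, because $m_f(x_0)=1$. So we can choose
$x_1$ with $f^k(x_1)=x_0$ such that $g^n(x_1)$ accumulates at every point of
$J$. We have
\[
A_\lambda(x_0,x_0)=\sum_{f^k(x')=x_0}m_{f^k}(x')\,A_{d^k\lambda}(x_1,x').
\]
If $x'\ne x_1$, then $R_\lambda(x_1,x')$ is finite, nonnegative and
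nonincreasing in $\lambda$, so $A_\lambda(x_1,x')\to0$. It follows that
\[
\gamma:=\liminf_{\lambda\to\infty}A_\lambda(x_1,x_1)>0 .
\]
The Rescaling Formula for $g^n$ gives
$A_\lambda(g^n(x_1),g^n(x_1))\ge A_{e^n\lambda}(x_1,x_1)$. Letting $g^n(x_1)$
tend to a point $\xi\in J$ along a subsequence, we obtain
\begin{equation}\label{Alower}
A_\lambda(\xi,\xi)\ge\gamma\qquad\text{for all $\xi\in J$ and all $\lambda>0$.}
\end{equation}

On the other hand, for almost every $\xi$,
\[
N_\lambda(f(\xi),f(\xi))=N_{d\lambda}(\xi,\xi)+S(\xi)-\sum_{\xi'}R_{d\lambda}(\xi,\xi').
\]
In particular the last sum is integrable. Since $\mu$ is invariant,
\[
\int A_\lambda(\xi,\xi)\,d\mu(\xi)
=-\int S\,d\mu+\int\sum_{\xi'}R_{d\lambda}(\xi,\xi')\,d\mu(\xi).
\]
By Proposition \ref{PropRes}(A) and (C), the last integrand decreases to $0$
almost everywhere as $\lambda\to\infty$. With (\ref{Alower}), this gives
$\int S\,d\mu\le-\gamma$.

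\medskip
\noindent III. {\it There is a repelling fixed point $\zeta$ of type {\rm II}.}

We will show that this contradicts the hypotheses. As $m_f(\zeta)\ge2$, the
Rescaling Formula gives
$R_\lambda(\zeta,\zeta)\ge2R_{d\lambda}(\zeta,\zeta)$. By Proposition
\ref{PropRes}(B), the point $x=\zeta$ therefore satisfies
\begin{equation}\label{Half}
R_{d\lambda}(x,y)\le\tfrac12R_\lambda(x,y)\qquad
\text{for all $y\in J$ and all $\lambda>0$.}
\end{equation}

We claim that infinitely many periodic points of type I satisfy (\ref{Half}) as
well. The reduction of $f$ at $\zeta$ has degree at least $2$, so it has
infinitely many periodic points (\cite{Fa}, Theorem 5.1). All but finitely many
components of $\PB\backslash\{\zeta\}$ are mapped by $f$ onto components, in the
way prescribed by the reduction. So there are infinitely many components $\cB$
with $f^n(\cB)=\cB$ for some $n\ge1$.

Choose a coordinate in which $\zeta$ is the Gauss point and such a $\cB$ is the
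open unit disc. Write $f^n=P/Q$ in lowest terms, with largest coefficient of
absolute value $1$. The reduction of $P(z)-zQ(z)$ is nonzero and vanishes at
$0$, so $\cB$ contains a periodic point $x$ of type I. No iterated preimage of
$\zeta$ lies in $\cB$, so $\mu(\cB)=0$ by (P1). For $y\notin\cB$, the function
$G_y$ is therefore harmonic on the disc $\cB$, and hence constant on its
closure. Thus $G(x,y)=G(\zeta,y)$ for $y\in J$. By the definition of
$R_\lambda$, also $R_\lambda(x,y)=R_\lambda(\zeta,y)$ for $y\in J$. This proves
the claim.

The set of $x$ satisfying (\ref{Half}) is closed, since $R_\lambda$ is
continuous in each variable. It is mapped into itself by $g$, by the Rescaling
Formula and the equality $g^{-1}(J)=J$. By the claim and our hypothesis on
$g$-orbits, it contains $J$.

For distinct $x,y\in J$ we now have $R_\lambda(x,y)\le2A_\lambda(x,y)$. Since
$J$ has no isolated points, the same bound holds for $x=y$. Thus $J$ contains no
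type I points, and for fixed $\lambda$ the function $R_\lambda(\xi,\xi)$ lies
between two positive constants on $J$. Put
$L(\lambda)=\int\log R_\lambda(\xi,\xi)\,d\mu(\xi)$. By (\ref{Half}),
$L(\lambda)-L(d\lambda)\ge\log2$. But the Rescaling Formula for $f$ and the
invariance of $\mu$ give
\[
L(\lambda)-L(d\lambda)=\int\log\Big(1+\sum_{\xi'}
\frac{R_{d\lambda}(\xi,\xi')}{R_{d\lambda}(\xi,\xi)}\Big)\,d\mu(\xi).
\]
By Proposition \ref{PropRes}, the integrand lies in $[0,\log d]$ and tends to
$0$ almost everywhere as $\lambda\to\infty$. This is a contradiction.
\end{proof}

\section{The limit field.}

In this section we replace a sequence of counterexamples to Theorem
\ref{ThmSmall} by a single pair of maps. Ultrafilter limits of rational maps are
studied by Favre--Gong \cite{FG}, following Luo, and were applied to common
preperiodic points in \cite{GY} and \cite{JY}. We take the limit at all places
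at once. This is the ultraproduct of globally valued fields of Ben Yaacov,
Destic, Hrushovski and Szachniewicz \cite{BDHS}, which is used for height gaps
in \cite{Hu} and \cite{LLY}. We include the short construction that we need.

\subsection{Adelic fields.}

\begin{definition}
An {\it adelic field} is a countable algebraically closed field $F$, together
with a measure space $(\Omega,dv)$ of nontrivial nonarchimedean absolute values
on $F$, such that for each $\alpha\in F^\times$ the function $\log|\alpha|_v$ is
integrable and has integral $0$.
\end{definition}

This is a special case of a proper adelic curve in the sense of Chen--Moriwaki
\cite{CM}. Let $\CC_v$ be the completion of $F$ at $v$. The height of a point
$x\in\PP^n(F)$ with lift $X$ is $h(x)=\int\log\|X\|_v\,dv\ge0$.

Let $f\in F(z)$ have degree $d\ge2$, and let $\rho_v(f)$, $H_v$, $\mu_{f,v}$ and
$G_{f,v}$ be the objects of Section 2 over $\CC_v$. Put
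$\hh_f=\lim d^{-n}h\circ f^n$. The product formula gives
$\int\rho_v(f)\,dv=2d\,h(f)$. The usual resultant estimate is
\[
-\rho_v(f)\ \le\ \log\|\tilde f(X)\|_v-d\log\|X\|_v-\log\|\tilde f\|_v\ \le\ 0 .
\]
It shows that $\hh_f(x)=\int H_v(X)\,dv$, and that
\begin{equation}\label{HeightComp}
|\hh_f(x)-d^{-n}h(f^n(x))|\le3\,d^{-n}h(f)\qquad(n\ge0).
\end{equation}
The same bound holds over the fields $\Kbar$ of Section 1. Integrating
(\ref{Green}) gives
\begin{equation}\label{Product}
\int G_{f,v}(x,y)\,dv=\hh_f(x)+\hh_f(y)\qquad\text{for distinct $x,y\in\PP^1(F)$.}
\end{equation}

Call $v$ {\it bad} if $\mu_{f,v}$ has no atoms, and {\it good} otherwise. By
(P2), $v$ is good exactly when $\rho_v$ vanishes on one of the countably many
conjugates of $f$ over $F$. So the set $\bad$ of bad places is measurable.

\begin{lemma}\label{LemEqui}
Let $x_1,x_2,\ldots\in\PP^1(F)$ be distinct points with $\hh_f(x_j)=0$.

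$A)$ Every infinite set of positive integers has an infinite subset $\cN$ such
that for almost every $v$, the measures $\frac1r\sum_{j\le r}\delta_{x_j}$ tend
to $\mu_{f,v}$ as $r\to\infty$ in $\cN$.

$B)$ If also $\hh_g(x_j)=0$ for all $j$, then $\mu_{f,v}=\mu_{g,v}$ for almost
every $v$, and $\hh_f=\hh_g$.
\end{lemma}

\begin{proof}
Form $E_r(v)$ as in Lemma \ref{LemEnergy}, with $\sigma_j=\delta_{x_j}$. Then
$E_r(v)\ge-2\rho_v(f)$ and $\liminf E_r(v)\ge0$, while $\int E_r\,dv=0$ by
(\ref{Product}). Lemmas \ref{LemL1} and \ref{LemEnergy} give (A). For (B), apply
(A) to $f$ and then, inside $\cN$, to $g$. The measures agree almost everywhere,
so the Green's functions do too. The heights agree by (\ref{Product}).
\end{proof}

\subsection{Passing to the limit.}\label{SecLimit}

Suppose Theorem \ref{ThmSmall} is false for some $d$ and $e$. Then for each
$i\ge1$ there are a field $K_i$ and maps $f_i,g_i$ satisfying its hypotheses,
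and distinct points $x_{1,i},\ldots,x_{i,i}$ with
\[
\hh_{f_i}(x_{j,i})+\hh_{g_i}(x_{j,i})\le\eta_i/i,
\qquad\text{where }\eta_i=h(f_i)+h(g_i).
\]
Here $\eta_i>0$, since two maps defined over $\overline\FF_p$ have the same
preperiodic points. Scale the lifts of $f_i$ and $g_i$ so that each has a
coefficient equal to $1$. Fix a nonprincipal ultrafilter $\cU$. The sequences
$(f_i)$ and $(g_i)$ define maps $f$ and $g$ of degrees $d$ and $e$ over the
ultraproduct $\prod_\cU\Kbar_i$. This field may have characteristic $0$.

\begin{proposition}\label{PropLimit}
The maps $f$ and $g$ are defined over a subfield $F\subset\prod_\cU\Kbar_i$
which has the structure of an adelic field, such that

$A)$ $\hh_f$ and $\hh_g$ have infinitely many common zeros in $\PP^1(F)$;

$B)$ $\bad$ has positive measure.
\end{proposition}

\begin{proof}
The classes of sequences $(\alpha_i)$ with $h(\alpha_i)=O(\eta_i)$ form an
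algebraically closed subfield of the ultraproduct. It contains the coefficients
of $f$ and $g$. By (\ref{HeightComp}), the distinct points $x_j=(x_{j,i})_i$ are
defined over it. Let $F$ be a countable algebraically closed subfield of it over
which $f$, $g$ and all the $x_j$ are defined.

List the elements of $F^\times$ as $\alpha_1,\alpha_2,\ldots$. Choose nonzero
representatives $\alpha_{j,i}$ and constants $t_j>0$ with
$2h(\alpha_{j,i})\le t_j\eta_i$ for all $i$, and put $c_j=2^{-j}/t_j$. For each
$i$, let $u$ run over the places of a finite extension of $K_i$ containing
$\alpha_{1,i},\ldots,\alpha_{i,i}$, with the weights $n_u$ which define the
height. Put
\[
\ell_i(u)=\sum_{j\le i}c_j\,\big|\log|\alpha_{j,i}|_u\big| .
\]
When $\ell_i(u)>0$, let $P_i(u)$ be the point of the compact space
$\Pi=\prod_j[-1/c_j,1/c_j]$ whose $j$th coordinate is
$\log|\alpha_{j,i}|_u/\ell_i(u)$ for $j\le i$, and $0$ for $j>i$. The measures
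\[
\eta_i^{-1}\sum_un_u\,\ell_i(u)\,\delta_{P_i(u)}
\]
have mass at most $1$. Let $dv$ be their weak limit along $\cU$. If $\phi$ is a
continuous function of finitely many coordinates, positively homogeneous of
degree $1$, then
\begin{equation}\label{Limit}
\int_\Pi\phi\,dv=\lim_\cU\ \eta_i^{-1}\sum_un_u\,
\phi\big((\log|\alpha_{j,i}|_u)_j\big).
\end{equation}

If $\alpha_j\alpha_k=\alpha_l$, apply this to $|v_j+v_k-v_l|$. If
$\alpha_j+\alpha_k=\alpha_l$, apply it to $\max(0,v_l-\max(v_j,v_k))$. In both
cases the integral is $0$. So for almost every $v\in\Pi$, the rule
$|\alpha_j|_v=\exp(v_j)$ defines a nonarchimedean absolute value on $F$. Let
$\Omega$ be the set of nontrivial absolute values obtained in this way. The
product formula follows from (\ref{Limit}), so $F$ is an adelic field.

Formula (\ref{Limit}) also shows that $h(y)=\lim_\cU h(y_i)/\eta_i$ for every
point $y=(y_i)$ of $\PP^n(F)$. By (\ref{HeightComp}), the same is true of the
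canonical heights. Consequently $h(f)+h(g)=1$, and both canonical heights vanish
at $0,1,\infty$ and at all the $x_j$. This proves (A).

Suppose almost every place is good. Then $G_{f,v}\ge0$ for almost every $v$. By
(\ref{Product}), for almost every $v$ the function $G_{f,v}$ vanishes on each
pair of distinct points in $\{0,1,\infty\}$. By (P2), the support of $\mu_{f,v}$
then lies on each of the three paths joining these points, so it is the Gauss
point. The same holds for $g$, by Lemma \ref{LemEqui}(B). Hence
$\rho_v(f)=\rho_v(g)=0$ almost everywhere, and $h(f)=h(g)=0$. This contradiction
proves (B).
\end{proof}

\section{Fibre curves.}

In this section we study the curves
\[
Z_k=\{(x,y)\in\PP^1\times\PP^1: f^k(x)=f^k(y)\}
\]
and their images under a second map. The correspondences $f^{-k}\circ f^k$ are a
classical tool for studying complex maps with the same canonical measure; see
\cite{LP}. We give $Z_k$ the reduced structure. Thus $Z_0$ is the diagonal, and
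$Z_{k-1}\subset Z_k$. Each component of $Z_k$ projects onto both factors.

Let $\cS$ be the monoid generated by $f$ and $g$ under composition.

\begin{definition}
A {\it fibre curve of level $k\ge1$} is an irreducible component of $Z_k$ which
is not contained in $Z_{k-1}$. The {\it orbit} of an irreducible curve $C$ is
the set of curves $(w\times w)(C)$ with $w\in\cS$.
\end{definition}

\begin{theorem}\label{ThmCurves}
Let $f$ and $g$ be maps of degree at least $2$ over an adelic field $F$, which
satisfy conditions $A)$ and $B)$ of Proposition {\rm \ref{PropLimit}}. If
$\Prep(f)\ne\Prep(g)$, then for every $k\ge1$ there is a fibre curve of level
$k$ with finite orbit.
\end{theorem}

The proof compares two estimates for the same energy. A fibre curve with
infinite orbit turns out to have nonnegative total energy over the bad places,
while Proposition \ref{PropLocal} gives the opposite sign. For the rest of the
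section we keep the hypotheses of the theorem. By Lemma \ref{LemEqui}(B), after
discarding a null set of places we may write $\mu_v$, $G_v$ and $\hh$ for the
objects attached to either map. Note that $\hh\circ w=\deg(w)\,\hh$ for all
$w\in\cS$.

\subsection{The energy of a curve.}

Let $C$ be a fibre curve of level $k$. Let $X$ be its normalization, and let
$a,b:X\to\PP^1$ be the projections. We will use the standard functorial
properties of the Laplacian on the Berkovich curve $X_v$, and the
Poincar\'e--Lelong formula (Thuillier \cite{Th}).

Since $f^k\circ a=f^k\circ b$, the maps $a$ and $b$ have the same degree $D$,
and $a^*\mu_v=b^*\mu_v$. Let $\nu_v=D^{-1}a^*\mu_v$, a probability measure on
$X_v$. For $w\in\cS$ put $a_w=w\circ a$, $b_w=w\circ b$ and $D_w=D\deg(w)$. Then
\[
a_w^*\mu_v=b_w^*\mu_v=D_w\,\nu_v .
\]

Suppose that $a_w\ne b_w$. Let $E_w$ be the pullback of the diagonal under
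$(a_w,b_w)$, an effective divisor on $X$. By (\ref{Green}), the function
$G_v(a_w(z),b_w(z))$ on $X(\CC_v)$ extends to a continuous function
$\Gamma_{w,v}:X_v\to(-\infty,\infty]$, with
\[
\Delta\Gamma_{w,v}=E_w-2D_w\nu_v .
\]
The set $X(\CC_v)$ is dense in $X_v$. Since $G_v$ is lower semicontinuous, and
is continuous off the diagonal, for all $z\in X_v$ we have
\begin{equation}\label{GammaG}
\Gamma_{w,v}(z)\ge G_v(a_w(z),b_w(z)),\quad
\text{with equality if $a_w(z)\ne b_w(z)$.}
\end{equation}
Put $I_v(w)=\int\Gamma_{w,v}\,d\nu_v$. We write $1$ for the identity of $\cS$.

\begin{lemma}\label{LemMono}
If $a_w\ne b_w$, then $I_v(w)$ is a finite, integrable function of $v$, and
\[
\int_{\bad}I_v(w)\,dv\ \le\ \int_{\bad}I_v(1)\,dv .
\]
\end{lemma}

\begin{proof}
The functions $a_{w*}\Gamma_{w,v}$ and $G_v(\cdot,a_{w*}E_w)$ on $\PB$ have the
same Laplacian, so they differ by a constant. Integrating against $\mu_v$ shows
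that the constant is $D_wI_v(w)$. Choose $x\in\PP^1(F)$ outside $a_w(E_w)$ with
$\hh(x)=0$. Then
\[
G_v(x,\,b_{w*}a_w^*\delta_x)=G_v(x,\,a_{w*}E_w)+D_wI_v(w).
\]
This shows that $I_v(w)$ is integrable. Since $\hh\circ a=\hh\circ b$, the
divisor $b_{w*}a_w^*\delta_x$ is supported on points of height $0$. Integrating
over $\Omega$ and using (\ref{Product}), we get
\[
\int_\Omega I_v(w)\,dv=-\frac{\hh(a_{w*}E_w)}{D_w}=-\frac{\hh(a_*E_w)}{D},
\]
where $\hh$ is extended additively to divisors. As $E_w\ge E_1$ and $\hh\ge0$,
it follows that $\int_\Omega I_v(w)\,dv\le\int_\Omega I_v(1)\,dv$.

At a good place $G_v\ge0$, so (\ref{Inv}) gives $G_v(w(x),w(y))\ge G_v(x,y)$.
Hence $I_v(w)\ge I_v(1)$ there. The lemma follows on subtracting the integrals
over the good places.
\end{proof}

\subsection{Curves with infinite orbit.}

Now suppose the orbit of $C$ is infinite. Choose $w_1,w_2,\ldots\in\cS$ such
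that the curves $C_n=(w_n\times w_n)(C)$ are distinct from each other and from
the diagonal. Abbreviate $a_{w_n}$, $b_{w_n}$, $D_{w_n}$ to $a_n$, $b_n$, $D_n$.
Let $\pi_{n,v}$ be the image of $\nu_v$ under the map $(a_n,b_n)$ to the
topological product $\PB\times\PB$.

\begin{lemma}\label{LemIndep}
There is a sequence of integers $r\to\infty$ along which
\[
\frac1r\sum_{n\le r}\pi_{n,v}\ \longrightarrow\ \mu_v\times\mu_v
\]
weakly, for almost every $v$.
\end{lemma}

\begin{proof}
For $\xi\in\PB$ put $\sigma_n(\xi)=D_n^{-1}b_{n*}a_n^*\delta_\xi$. This is a
probability measure which depends weakly continuously on $\xi$, and
\begin{equation}\label{Disint}
\pi_{n,v}=\int\delta_\xi\times\sigma_n(\xi)\,d\mu_v(\xi).
\end{equation}
Let $x_1,x_2,\ldots$ be distinct points of height $0$, and let $\cN$ be given by
Lemma \ref{LemEqui}(A). Each $\sigma_n(x_j)$ is supported on points of height
$0$. If $n\ne m$, then $C_n\cap C_m$ is finite, so $\sigma_n(x_j)$ and
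$\sigma_m(x_j)$ have disjoint supports for all $j\ge j_0(n,m)$. Put
\[
P_{n,m}(v)=\liminf_{l\in\cN}\ \frac1l\sum_{j_0\le j\le l}
G_v\big(\sigma_n(x_j),\sigma_m(x_j)\big).
\]
Each summand is at least $-2\rho_v(f)$, and has integral $0$ by
(\ref{Product}). So $\int P_{n,m}\,dv\le0$ by Fatou's lemma. The function
$\xi\mapsto G_v(\sigma_n(\xi),\sigma_m(\xi))$ is lower semicontinuous, so for
almost every $v$ its $\mu_v$-integral is at most $P_{n,m}(v)$.

Let $P_r(v)$ be the average of $P_{n,m}(v)$ over distinct $n,m\le r$. Let
$E_{r,v}(\xi)$ be the quantity of Lemma \ref{LemEnergy} for the measures
$\sigma_n(\xi)$. We have shown that
\[
P_r(v)\ge\int E_{r,v}\,d\mu_v,\qquad\int P_r\,dv\le0 .
\]
By Lemma \ref{LemEnergy} and Fatou's lemma, $\liminf P_r(v)\ge0$. By Lemma
\ref{LemL1}, there is a sequence of values of $r$ along which $P_r(v)\to0$ for
almost every $v$.

Fix such a $v$, and apply Lemma \ref{LemL1} on $(\PB,\mu_v)$. Every subsequence
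of our sequence has a further subsequence along which $E_{r,v}(\xi)\to0$ for
$\mu_v$-almost every $\xi$. For these $\xi$, Lemma \ref{LemEnergy} gives
$\frac1r\sum_{n\le r}\sigma_n(\xi)\to\mu_v$. The result follows from
(\ref{Disint}) and dominated convergence.
\end{proof}

\begin{proposition}\label{PropWander}
Let $C$ be a fibre curve with infinite orbit. Then

$A)$ for almost every bad $v$, we have $a(z)\ne b(z)$ for $\nu_v$-almost every
$z\in X_v$;

$B)$ $\int_{\bad}I_v(1)\,dv\ge0$.
\end{proposition}

\begin{proof}
Let $r$ run through the sequence of Lemma \ref{LemIndep}.

(A) Each $\pi_{n,v}$ gives the diagonal a mass of at least
$\nu_v\{z:a(z)=b(z)\}$. The diagonal is closed, so the same is true of
$\mu_v\times\mu_v$. If $v$ is bad, this last mass is $0$.

(B) By (\ref{GammaG}), $I_v(w_n)\ge\int G_v\,d\pi_{n,v}\ge-2\rho_v(f)$. Lower
semicontinuity gives
\[
\liminf_r\frac1r\sum_{n\le r}I_v(w_n)\ \ge\ G_v(\mu_v,\mu_v)=0
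\]
for almost every $v$. Integrate over $\bad$, and apply Fatou's lemma and Lemma
\ref{LemMono}.
\end{proof}

It remains to combine this with the local inequality.

\begin{proof}[Proof of Theorem \ref{ThmCurves}]
By Theorem \ref{ThmBD}, all but finitely many $x\in\Prep(f)$ have infinite
$g$-orbit. Each such orbit consists of points of height $0$, and there are
countably many of them. By Lemma \ref{LemEqui}(A), for almost every $v$ all
these orbits accumulate at every point of the support of $\mu_v$. Every
preperiodic point of $f$ over $\CC_v$ is defined over $F$, so this is the
hypothesis on $g$ in Proposition \ref{PropLocal}.

Fix $k$, and suppose every fibre curve $C$ of level $k$ has infinite orbit.
Write $a_C$, $b_C$, $D_C$ and $I_v(C)$ for its projections, their degree, and
its energy $I_v(1)$. Let $q$ be the inseparable degree of $f$. The fibre of
$Z_k$ over a type I point $\xi$ is the divisor
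$q^{-k}(f^k)^*\delta_{f^k(\xi)}$. Subtract the fibre of $Z_{k-1}$, and put
$y=f^{k-1}(\xi)$. This gives
\begin{equation}\label{Level}
\sum_Cb_{C*}a_C^*\delta_\xi=q^{1-k}\,(f^{k-1})^*
\big(q^{-1}f^*\delta_{f(y)}-\delta_y\big).
\end{equation}
By continuity, (\ref{Level}) holds for all $\xi\in\PB$.

For almost every bad $v$, Proposition \ref{PropWander}(A) shows that for
$\mu_v$-almost every $\xi$, the left side of (\ref{Level}) has no mass at $\xi$.
The mass of the right side at $\xi$ is
\[
q^{1-k}\,m_{f^{k-1}}(\xi)\,\big(m_f(y)/q-1\big).
\]
So $m_f(y)=q$ for almost every $\xi$. As $\mu_v$ is invariant, $f$ is split at
$v$.

Now integrate $G_v(\xi,\cdot)$ against (\ref{Level}), and then integrate with
respect to $\mu_v$. Use the case of equality in (\ref{GammaG}) on the left, and
(\ref{Inv}) on the right. The result is
\[
\sum_CD_C\,I_v(C)=q^{1-k}\int S_v\,d\mu_v ,
\]
where $S_v$ is the function $S$ of Section 4 at the place $v$. It is bounded
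below and the left side is finite, so $S_v$ is integrable. By Proposition
\ref{PropLocal}, $\sum_CD_CI_v(C)<0$ for almost every bad $v$. Since $\bad$ has
positive measure, this contradicts Proposition \ref{PropWander}(B).
\end{proof}

\section{Specialization.}

In this section we return to the original maps $f_i$ and $g_i$. The reason for
working with fibre curves is that curves of different levels remain distinct
under specialization. We begin by showing how they produce preperiodic points.

\subsection{From curves to points.}

\begin{proposition}\label{PropPoints}
Let $f$ and $g$ be maps of degree at least $2$ over an algebraically closed
field $\kappa$. Suppose that for every $k\ge1$ there is a fibre curve of level
$k$ with finite orbit. If $\Prep(f)\cap\Prep(g)$ is finite, then it has at most
two points.
\end{proposition}

\begin{proof}
Let $\cR_k$ be the union of the components of $Z_k$ which have finite orbit. It
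is symmetric and contains the diagonal. If $C$ and $C'$ are two of its
components, then the composite relation $C'\circ C$ is a finite union of curves
in $Z_k$, and
\[
(w\times w)(C'\circ C)\ \subset\ (w\times w)(C')\circ(w\times w)(C)
\]
for all $w\in\cS$. So $C'\circ C\subset\cR_k$, and $\cR_k$ is an equivalence
relation. These relations increase with $k$, and each is mapped into itself by
$f\times f$. Let $\cR$ be their union, and let $\cE$ be the set of points whose
$\cR$-class is finite.

We first show that $\cE$ is finite. Write $Z_k=\{s_k(x)=s_k(y)\}$ with $s_k$
separable, and let $x$ be transcendental over $\kappa$. The Galois group of the
normal closure of $\kappa(x)/\kappa(s_k(x))$ permutes the roots $y$ of
$s_k(y)=s_k(x)$, and the $\cR_k$-class of $x$ is a block for this action. By
L\"uroth's theorem, the fixed field of its stabilizer is $\kappa(\theta_k(x))$
for a separable map $\theta_k$. Thus $\cR_k=\{\theta_k(x)=\theta_k(y)\}$. As
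$\cR_k$ has at least $k+1$ components, $\deg\theta_k\to\infty$. In any
characteristic, the Riemann--Hurwitz formula gives
\begin{equation}\label{RH}
\sum_{y}\big(\deg\theta-\#\theta^{-1}(y)\big)\le2\deg\theta-2
\end{equation}
for each separable map $\theta$. A finite $\cR$-class is a fibre of $\theta_k$
for all large $k$. By (\ref{RH}) there are at most two such classes, so $\cE$ is
finite.

Next, $f$ maps each $\cR$-class into an $\cR$-class, so
$f^{-1}(\cE)\subset\cE$. As $\cE$ is finite, each of its points has exactly one
preimage under $f$. The maps $f$ and $s_1$ have the same fibres, and
$\deg s_1\ge2$ because there is a fibre curve of level $1$. Applying (\ref{RH})
to $s_1$ gives $\#\cE\le2$.

Finally, let $x$ be a common preperiodic point, and let $(x,y)$ lie on a
component $C$ of some $\cR_k$. Then $f^k(y)=f^k(x)$, so $y\in\Prep(f)$. The
points $(g^n(x),g^n(y))$ lie on finitely many curves, none of them vertical, and
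they have finitely many first coordinates. So $y\in\Prep(g)$. Thus
$\Prep(f)\cap\Prep(g)$ is a union of $\cR$-classes. If it is finite, it is
contained in $\cE$.
\end{proof}

\subsection{Proof of the main theorem.}

\begin{proof}[Proof of Theorem \ref{ThmSmall}]
Suppose the theorem is false, and let $f_i$, $g_i$, $f$, $g$ and $F$ be as in
\S\ref{SecLimit}. Let $\Lambda\subset F$ be the ring generated by the
coefficients of $f$ and $g$. The ideal of relations over $\mathbb Z$ among these
coefficients is finitely generated. So for a set of indices $i$ belonging to
$\cU$, there is a homomorphism $\Lambda\to\Kbar_i$ taking $f$ to $f_i$ and $g$
to $g_i$. Likewise, $f_i$ has the same inseparable degree $q$ as $f$ for a set
of indices in $\cU$. Fix an index $i$ with both properties.

By the extension theorem for places, the homomorphism extends to a valuation
ring $\cO$ of $F$, with kernel the maximal ideal. Its image $\kappa$ is
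algebraically closed, so it contains the coordinates of all preperiodic points
of $f_i$ and $g_i$. The maps $f$ and $g$ have good reduction over $\cO$, with
reductions $f_i$ and $g_i$. By Theorem \ref{ThmBD}, the set
$\Prep(f_i)\cap\Prep(g_i)$ is finite.

We claim that $\Prep(f)\ne\Prep(g)$. For $n>m$, the form
$\tilde f^n(X)\wedge\tilde f^m(X)$ has nonzero reduction. So every preperiodic
point of $f_i$ is the reduction of a preperiodic point of $f$. If the claim were
false, the infinite set $\Prep(f_i)$ would therefore be contained in
$\Prep(g_i)$.

By Theorem \ref{ThmCurves}, for every $k$ there is a fibre curve $C$ for $f$ of
level $k$ with finite orbit. Write
\[
\tilde f^k(X)\wedge\tilde f^k(Y)=\Phi_k(X,Y)^{q^k},
\]
where $\Phi_k$ is a squarefree equation for $Z_k$. It has coefficients in $\cO$.
Since $f_i$ has inseparable degree $q$, the reduction of $\Phi_k$ is again
squarefree, and defines the corresponding curve for $f_i$. A primitive equation
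for $C$ divides $\Phi_k/\Phi_{k-1}$. Hence every component $C'$ of the reduction
of $C$ is a fibre curve of level $k$ for $f_i$.

Each point of $C'$ is the reduction of a point of $C$. So for $w\in\cS$ with
reduction $\bar w$, the curve $(\bar w\times\bar w)(C')$ lies in the reduction
of $(w\times w)(C)$. There are only finitely many such reductions, so $C'$ has
finite orbit under $f_i$ and $g_i$.

By Proposition \ref{PropPoints}, $f_i$ and $g_i$ have at most two common
preperiodic points. But $0$, $1$ and $\infty$ are preperiodic for both. This
contradiction proves Theorem \ref{ThmSmall}, and with it Theorem \ref{ThmMain}.
\end{proof}

\end{document}
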